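\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{external}{External input}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dd}{\,d}
\newcommand{\one}{\mathbf1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pc}{p_{\mathrm c}}

\title[The $k$-linear restriction estimate]{The $k$-linear restriction estimate in $\mathbb R^n$\\ by a Tomas--Stein argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
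We give an elementary proof of Temur's $(n-2)$-linear extension estimate for transverse curved hypersurfaces in $\R^n$. We cover half of a level set by Lipschitz graphs, using the Loomis--Whitney inequality, and run the Tomas--Stein argument on their union. No polynomial partitioning, wave packet decomposition, multilinear restriction or Kakeya theorem, or epsilon removal is needed. The same proof gives the $k$-linear estimate for every $2\le k\le n-1$ and every product exponent $p>2(n+k)/(k(n+k-2))$.
\end{abstract}
\maketitle

\section{Introduction}

Curvature and transversality both improve the integrability of Fourier extensions. For one curved hypersurface and $L^2$ data, the gain is measured by the Tomas--Stein theorem \cite{Tomas,Stein}. For $k$ transverse hypersurfaces, curved or not, Bennett, Carbery, and Tao \cite{BCT} bounded the product of the extensions locally in $L^{2/(k-1)}$, with a small power loss.

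When both effects are present, the conjectured critical exponent in $\R^n$ is
\begin{equation}\label{exponent}
 \pc=\frac{2(n+k)}{k(n+k-2)};
\end{equation}
see \cite{BC} for a recent account. For $k=2$, the range $p>\pc$ is due to Wolff \cite{Wolff} for the cone and Tao \cite{Tao} for the paraboloid, with extensions by Lee \cite{Lee} and Vargas \cite{Vargas}. Guth \cite{Guth} proved a weaker, $k$-broad, estimate for all $k$. Bejenaru treated surfaces with a conical structure \cite{BejMulti} and then the case $k=n-1$ \cite{BejCurv}.

The closest earlier work is that of Temur \cite{Temur}, who settled $k=n-2$ for $n\ge5$. That proof descends through algebraic varieties by polynomial partitioning, inside an induction on the radius. It relies on localized multilinear restriction \cite{BejLoc,BDH}, a Kakeya--Brascamp--Lieb inequality \cite{Maldague}, and epsilon removal \cite{BejLoc}. We give a direct proof that uses none of these. It does not depend on the value of $k$, so throughout we let
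\[
 2\le k\le n-1,\qquad m=n-k.
\]

The hypotheses are those of \cite{Temur}. For $1\le i\le k$, let $S_i\subset\R^n$ be a compact patch in the interior of a smooth hypersurface, with unit normal $N_i$, shape operator $A_i=-dN_i$, and extension operator
\[
 E_if(x)=\int_{S_i}e^{ix\cdot\zeta}f(\zeta)\dd\sigma_i(\zeta).
\]
For all $(\zeta_1,\ldots,\zeta_k)\in S_1\times\cdots\times S_k$ we require
\begin{equation}\label{trans}
 |N_1(\zeta_1)\wedge\cdots\wedge N_k(\zeta_k)|\ge\nu>0
\end{equation}
and, with $W=\spn\{N_1(\zeta_1),\ldots,N_k(\zeta_k)\}^\perp$ and a fixed $\kappa>0$,
\begin{equation}\label{curv}
 |\pi_WA_i(\zeta_i)v|\ge\kappa|v|\qquad(v\in W,\ 1\le i\le k).
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{trans} and \eqref{curv}. For every $p>\pc$ and all $f_i\in L^2(S_i)$,
\begin{equation}\label{global}
 \Bigl\|\prod_{i=1}^kE_if_i\Bigr\|_{L^p(\R^n)}\le C_p\prod_{i=1}^k\|f_i\|_{L^2(S_i)}.
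\end{equation}
Moreover, for every $\eps>0$ and every ball $B_R$ of radius $R\ge2$,
\begin{equation}\label{local}
 \Bigl\|\prod_{i=1}^kE_if_i\Bigr\|_{L^{\pc}(B_R)}\le C_\eps R^\eps\prod_{i=1}^k\|f_i\|_{L^2(S_i)}.
\end{equation}
\end{theorem}

At $k=n-2$ we have $\pc=2(n-1)/(n-2)^2$, and this is \cite[Theorem~1.1]{Temur}. For $3\le k\le n-3$ we know of no earlier proof.

Here is the plan. Normalize $\|f_i\|_2=1$, and suppose that $|E_if_i|\ge H_i$ for all $i$ on a set of $N$ lattice points. A \emph{sheet} is a subset of a Lipschitz graph of small slope over the span of $N_2,\ldots,N_k$. We ignore small powers of $N$. Transversality implies that half of the points lie on
\[
 M\lesssim N^{2-k}(H_2\cdots H_k)^{-2}
\]
sheets. Curvature implies that the part of $E_1E_1^*$ connecting two sheets at distance $d$ has norm about $d^{-m/2}$. The Tomas--Stein summation then gives
\[
 NH_1^2\lesssim\sum_{d\text{ dyadic}}\min(d,Md^{-m/2})\lesssim M^{2/(m+2)}.
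\]
If $H_1$ is the largest height, eliminating $M$ yields $N\lesssim(H_1\cdots H_k)^{-\pc}$.

Several ingredients adapt known ideas. Estimating large values through a Gram matrix is the Hal\'asz--Montgomery method \cite{Montgomery}. Lemma~\ref{fft} uses the Cooley--Tukey factorization \cite{CT}, as Dyatlov and Jin \cite{DJ} did for the fractal uncertainty principle. Lemma~\ref{bush} is a form of the geometry of tubes through one point in \cite{Wolff,Tao}, and the gain from thin frequency support that follows it parallels \cite{BejLoc}. Lemma~\ref{count} iterates Loomis--Whitney as in Guth's short proof of multilinear Kakeya \cite{GuthShort}, which also covers Lipschitz curves and credits related ideas to Cs\"ornyei and Jones. Covering finite planar sets by Lipschitz graphs goes back to the Erd\H os--Szekeres theorem; see \cite{ACP}.

\section{Notation and external results}

From now on $|\cdot|$ is the maximum norm on each Euclidean space, and Lipschitz constants refer to it. We write $e(s)=\exp(2\pi is)$, and $\hat x_i$ for the vector $x$ with its $i$th coordinate deleted. The grid of side $r$ consists of the cubes $r(v+[0,1)^n)$, $v\in\Z^n$. Besides Parseval's identity and integration by parts, we use three classical facts.

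\begin{external}[Loomis--Whitney \cite{LW}]\label{lw}
For nonnegative functions $g_1,\ldots,g_k$ on $\Z^{k-1}$,
\[
 \sum_{v\in\Z^k}\prod_{i=1}^kg_i(\hat v_i)^{1/(k-1)}
 \le\prod_{i=1}^k\Bigl(\sum_{\Z^{k-1}}g_i\Bigr)^{1/(k-1)}.
\]
\end{external}

\begin{external}[Schur's test]
If every row and every column of a matrix has $\ell^1$ norm at most $a$, then its operator norm on $\ell^2$ is at most $a$.
\end{external}

\begin{external}[Lipschitz extension \cite{McShane}]\label{extension}
Let $\Theta\subset\R^a\times\R^b$ be nonempty, and suppose that $|\omega-\omega'|\le C|\eta-\eta'|+\mu$ for all $(\eta,\omega),(\eta',\omega')\in\Theta$, where $\mu\ge0$. Then there is $h:\R^a\to\R^b$ with $\Lip h\le C$ such that $|\omega-h(\eta)|\le\mu$ on $\Theta$.
\end{external}

For the last statement, take $h_l(\eta)=\inf_{(\eta',\omega')\in\Theta}(\omega_l'+C|\eta-\eta'|)$ in each coordinate.

\section{Normal form and parameters}\label{normalform}

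Fix a tuple $(\zeta_1,\ldots,\zeta_k)$ and an orthonormal basis $v_1,\ldots,v_m$ of $W$. By \eqref{trans}, the matrix $P$ with columns $N_1(\zeta_1),\ldots,N_k(\zeta_k),v_1,\ldots,v_m$ is invertible. The $i$th coordinate of $P^{\mathsf T}(\zeta-\zeta_i)$ is $N_i(\zeta_i)\cdot(\zeta-\zeta_i)$. On the $i$th hypersurface this function has a critical point at $\zeta_i$, with Hessian $\langle A_i\cdot,\cdot\rangle$. Near the origin, the image of that hypersurface under $\zeta\mapsto P^{\mathsf T}(\zeta-\zeta_i)$ is therefore a graph
\[
 \Sigma_i(\xi)=(\xi_1,\ldots,\xi_{i-1},\phi_i(\xi),\xi_i,\ldots,\xi_{n-1}),
 \qquad\phi_i(0)=0,\quad\nabla\phi_i(0)=0.
\]
After cutting off $\phi_i$ outside a small neighborhood of $0$, we may assume that $\phi_i\in C_c^\infty(\R^{n-1})$ and $|\nabla\phi_i|\le1$.

Write $\xi=(\eta,\omega)\in\R^{k-1}\times\R^m$. Since $P^{\mathsf T}v_j$ is the $(k+j)$th coordinate vector, $\partial_\omega^2\phi_i(0)$ is the matrix $(\langle A_iv_j,v_l\rangle)_{j,l}$, which is invertible by \eqref{curv}. Apply the inverse function theorem to $\xi\mapsto(\eta,\partial_\omega\phi_i(\xi))$. We obtain an open cube $U\subset[-\frac12,\frac12]^{n-1}$, centred at $0$, such that for every $i$
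\begin{equation}\label{inverse}
 |\omega-\omega'|\le C\bigl(|\eta-\eta'|+|\partial_\omega\phi_i(\xi)-\partial_\omega\phi_i(\xi')|\bigr)
 \qquad(\xi,\xi'\in U).
\end{equation}

Given $0<\eps<1/4$, we make three choices, in this order.
\begin{enumerate}
\item An integer $L\ge2$, large in terms of $\eps$, $U$, and the $\phi_i$, as required in Section~\ref{curvature}.
\item An integer $K$ with $K^\eps\ge(L+1)^{nk}$.
\item A function $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, equal to one near $0$, such that $|\nabla\phi_i|\le1/(2K)$ on $\supp\chi$ for every $i$.
\end{enumerate}
Constants called $C$ depend only on $n$, $U$, and the $\phi_i$. Constants implicit in $\lesssim$ and $O(\cdot)$ may also depend on $\eps$ and these three choices.

Define
\[
 T_if(x)=\int e(x\cdot\Sigma_i(\xi))\chi(\xi)f(\xi)\dd\xi,
 \qquad
 G_i(x)=\int e(x\cdot\Sigma_i(\xi))\chi(\xi)^2\dd\xi.
\]
If $f\in L^2(S_i)$ is supported close enough to $\zeta_i$, then
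\begin{equation}\label{change}
 |E_if(2\pi Px)|=|T_ig(x)|\quad\text{for some $g$ with }\|g\|_2\lesssim\|f\|_2.
\end{equation}
We study $T_if$ on $\Z^n$, where $T_iT_i^*$ has the matrix $G_i(x-x')$.

Write
\[
 x=(t,y,z)\in\R\times\R^{k-1}\times\R^m,\qquad w=(t,z).
\]
A finite set $\Gamma\subset\Z^n$ is a \emph{sheet} if
\begin{equation}\label{sheet}
 |w-w'|\le L^{-1}|y-y'|\qquad(x,x'\in\Gamma).
\end{equation}
A finite set $Y\subset\Z^n$ is \emph{$i$-spacelike} if
\begin{equation}\label{spacelike}
 |x_i-x_i'|\le K|\hat x_i-\hat x_i'|\qquad(x,x'\in Y).
\end{equation}
Both properties pass to subsets. The definition of a sheet singles out the index $1$. The setting is symmetric under permutations of $1,\ldots,k$, and we take $L$ large enough for each choice of distinguished index.

\section{Fourier sums on Lipschitz graphs}

Parseval's identity survives a small Lipschitz perturbation of the phase, up to a small power loss.

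\begin{lemma}\label{fft}
There is $\delta=\delta(n,\eps)>0$ with the following property. Let $\gamma,h:\R^{k-1}\to\R^{m+1}$ be Lipschitz, with $\Lip\gamma\cdot\Lip h\le\delta$. If $F:\Z^{k-1}\to\mathbb C$ is supported in a cube of side $r\ge1$, then
\[
 \int_{[-1/2,1/2]^{k-1}}\Bigl|\sum_yF(y)\,e\bigl(y\cdot\eta+\gamma(y)\cdot h(\eta)\bigr)\Bigr|^2d\eta
 \lesssim r^{\eps/2}\|F\|_{\ell^2}^2.
\]
\end{lemma}

\begin{proof}
Take $\delta=1/b$, where $b$ is an integer with $b^{\eps/2}\ge\exp(4\pi n)$. Replacing $(\gamma,h)$ by $(c\gamma,h/c)$, we may assume that $\Lip\gamma\le1/b$ and $\Lip h\le1$. We show by induction on $J\ge0$ that, for all such pairs, the kernel $e(y\cdot\eta+\gamma(y)\cdot h(\eta))$ defines an operator
\[
 \ell^2(\{0,\ldots,b^J-1\}^{k-1})\longrightarrow L^2([0,1)^{k-1})
 \quad\text{of norm at most }\exp(2\pi nJ).
\]
The lemma follows by translating $y$ and $\eta$ and taking the least $J$ with $b^J>r$.

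The case $J=0$ is trivial, so let $J\ge1$. Subtracting a constant from $h$ multiplies the kernel by a unimodular function of $y$. We may thus assume that $h(0)=0$, and hence $|h|\le1$ on the unit cube. Write
\[
 y=by_1+y_0,\qquad \eta=(\eta_0+\eta_1)/b,\qquad
 y_0,\eta_0\in\{0,\ldots,b-1\}^{k-1},\quad\eta_1\in[0,1)^{k-1}.
\]
Modulo the integer $y_1\cdot\eta_0$, the phase equals
\[
 \frac{y_0\cdot\eta_0}b+\Bigl[y_1\cdot\eta_1+\gamma(by_1)\cdot h(\eta)\Bigr]
 +\Bigl[\frac{y_0}b\cdot\eta_1+\bigl(\gamma(y)-\gamma(by_1)\bigr)\cdot h(\eta)\Bigr].
\]
The last bracket is a sum of $n$ products $\alpha(y)\beta(\eta)$ with $|\alpha|,|\beta|\le1$. Multiplying a kernel by $e(\alpha(y)\beta(\eta))$ increases the operator norm by at most a factor $\exp(2\pi)$, as one sees by expanding the exponential in its power series. We may therefore delete that bracket at the cost of a factor $\exp(2\pi n)$.

For fixed $\eta_0$, the first bracket is a phase of the original form in $(y_1,\eta_1)$, with the functions $\gamma(by_1)/b$ and $b\,h((\eta_0+\eta_1)/b)$. These obey the same Lipschitz bounds as $\gamma$ and $h$. Put
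\[
 F_{\eta_0}(y_1)=\sum_{y_0}e(y_0\cdot\eta_0/b)F(by_1+y_0).
\]
By induction, the remaining operator sends $F$ to a function whose squared norm is at most
\[
 \exp(4\pi n(J-1))\,b^{-(k-1)}\sum_{\eta_0}\|F_{\eta_0}\|_{\ell^2}^2
 =\exp(4\pi n(J-1))\|F\|_{\ell^2}^2.
\]
The equality is Parseval's identity on $(\Z/b\Z)^{k-1}$.
\end{proof}

\section{Curvature and sheets}\label{curvature}

In this section we drop the index $1$ from $\phi,\Sigma,T,G$, and $\hat x=(y,z)$. Let
\[
 \ell_x(\xi)=\nabla_\xi\bigl(x\cdot\Sigma(\xi)\bigr)=\hat x+t\nabla\phi(\xi).
\]
The first lemma says that the frequencies which travel from one point to a sheet lie near a Lipschitz graph over $\eta$.

\begin{lemma}\label{bush}
Let $L$ be sufficiently large and $0<r\le d/12$. Suppose that $x,x'$ belong to a sheet, that $d\le|x|,|x'|\le4d$, and that $\xi,\xi'\in U$ satisfy $|\ell_x(\xi)|,|\ell_{x'}(\xi')|\le6r$. Then
\begin{equation}\label{busheq}
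 |x-x'|\le C(d|\xi-\xi'|+r),\qquad
 |\omega-\omega'|\le C(|\eta-\eta'|+r/d).
\end{equation}
\end{lemma}

\begin{proof}
Since $|\hat x|\le|t|+6r$, we have $d/2\le|t|\le4d$. Subtracting $\ell_{x'}(\xi')$ from $\ell_x(\xi)$ and using \eqref{sheet},
\[
 \bigl|\hat x-\hat x'+t\bigl(\nabla\phi(\xi)-\nabla\phi(\xi')\bigr)\bigr|
 \le|t-t'|+12r\le L^{-1}|y-y'|+12r.
\]
The $y$-components give $|y-y'|\le C(d|\xi-\xi'|+r)$. This is the first assertion, because $|x-x'|=|y-y'|$. The $z$-components give
\[
 \frac d2\,|\partial_\omega\phi(\xi)-\partial_\omega\phi(\xi')|
 \le2L^{-1}|y-y'|+12r\le C\bigl(L^{-1}d|\xi-\xi'|+r\bigr).
\]
Insert this into \eqref{inverse}. For large $L$, the term $CL^{-1}|\omega-\omega'|$ is absorbed by the left side.
\end{proof}

\begin{proposition}[Dispersion between sheets]\label{dispersion}
Let $L$ be sufficiently large and $d\ge1$. If $\Gamma,\Gamma'$ are sheets with $d\le|x-x'|\le4d$ for all $x\in\Gamma$ and $x'\in\Gamma'$, then
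\[
 \|\one_\Gamma TT^*\one_{\Gamma'}\|_{\ell^2\to\ell^2}\lesssim d^{-m/2+\eps}.
\]
\end{proposition}

\begin{proof}
The sheets, if nonempty, have $O(d^n)$ points each. Since $|G|\le1$, we may assume that $d$ is large. Put $r=d^{1/2+\eps/(2m)}$. The grid of side $r$ cuts $\Gamma$ into nonempty pieces $q$ and $\Gamma'$ into nonempty pieces $q'$. Choose points $c_q\in q$ and $c_{q'}\in q'$. Fix a smooth even function $0\le\psi\le1$, equal to one on $[-5,5]^{n-1}$ and supported in $[-6,6]^{n-1}$, and set
\[
 \psi_{qq'}(\xi)=\chi(\xi)^2\,\psi\bigl(\ell_{c_q-c_{q'}}(\xi)/r\bigr).
\]

We first localize the kernel. Let $x\in q$, $x'\in q'$, and $\ell=\ell_{x-x'}$. Then $|\ell-\ell_{c_q-c_{q'}}|\le4r$, so $|\ell|\ge r$ on the support of $\chi^2-\psi_{qq'}$. On that support, the derivatives of order $j$ of $\chi^2-\psi_{qq'}$ and of $r\ell/(\ell\cdot\ell)$ are $O_j((d/r)^j)$. Each integration by parts therefore gains a factor $d/r^2=d^{-\eps/m}$, and
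\[
 G(x-x')=\int e\bigl((x-x')\cdot\Sigma(\xi)\bigr)\psi_{qq'}(\xi)\dd\xi+O(d^{-2n}).
\]
By Schur's test, the error has operator norm $O(d^{-n})$.

Test the main term against $F\in\ell^2(\Gamma)$ and $F'\in\ell^2(\Gamma')$. Put
\[
 u_q(\xi)=\sum_{x\in q}F(x)e(-x\cdot\Sigma(\xi)),
\]
and define $u'_{q'}$ from $F'$ in the same way. By Cauchy--Schwarz, the resulting form satisfies
\[
 \Bigl|\sum_{q,q'}\int\psi_{qq'}\,\overline{u_q}\,u'_{q'}\Bigr|^2
 \le\Bigl(\sum_{q,q'}\int\psi_{qq'}|u_q|^2\Bigr)\Bigl(\sum_{q,q'}\int\psi_{qq'}|u'_{q'}|^2\Bigr).
\]
The two factors are symmetric. With $\Psi_q=\sum_{q'}\psi_{qq'}$, it thus suffices to prove, for each $q$, that
\begin{equation}\label{onepiece}
 \int\Psi_q|u_q|^2\lesssim d^{-m/2+\eps}\|F\|_{\ell^2(q)}^2.
\end{equation}

Apply Lemma~\ref{bush} to the points $c_{q'}-c_q$ of the sheet $\Gamma'-c_q$. The first bound in \eqref{busheq}, with $\xi=\xi'$, shows that boundedly many terms of $\Psi_q(\xi)$ are nonzero. Hence $\Psi_q\lesssim1$. The second bound and External input~\ref{extension} provide $h:\R^{k-1}\to\R^m$, with $\Lip h\le C$, such that $|\omega-h(\eta)|\le Cr/d$ wherever $\Psi_q\ne0$. Consequently
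\begin{equation}\label{slices}
 \int\Psi_q|u_q|^2\lesssim
 \int_{|v|\le Cr/d}\int_{[-1/2,1/2]^{k-1}}|u_q(\eta,h(\eta)+v)|^2\dd\eta\dd v.
\end{equation}
By External input~\ref{extension} again, $q$ lies on a graph $w=\gamma(y)$ with $\Lip\gamma\le1/L$. For $x\in q$,
\[
 x\cdot\Sigma(\eta,h(\eta)+v)=y\cdot\eta+\gamma(y)\cdot h_v(\eta),
 \qquad h_v(\eta)=\bigl(\phi(\eta,h(\eta)+v),\,h(\eta)+v\bigr),
\]
and $\Lip h_v\le C$. If $L\ge C/\delta$, then Lemma~\ref{fft}, after complex conjugation, bounds the inner integral in \eqref{slices} by $O(r^{\eps/2}\|F\|_{\ell^2(q)}^2)$. The outer integral contributes $O((r/d)^m)=O(d^{-m/2+\eps/2})$. This proves \eqref{onepiece}.
\end{proof}

\section{Energy on finite sets}

For a finite set $X\subset\Z^n$, let $\lambda_i(X)$ be the best constant in
\[
 \sum_{x\in X}|T_if(x)|^2\le\lambda_i(X)\|f\|_2^2.
\]
This is subadditive in $X$, and it equals the norm of the matrix $(G_i(x-x'))_{x,x'\in X}$.

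\begin{lemma}\label{spacelikelemma}
If $Y$ is $i$-spacelike, then $\lambda_i(Y)\lesssim1$.
\end{lemma}

\begin{proof}
Suppose that $|x_i|\le K|\hat x_i|$. On $\supp\chi$ we have $|\hat x_i+x_i\nabla\phi_i|\ge|\hat x_i|/2\ge|x|/(2K)$. Integration by parts gives $|G_i(x)|\lesssim(1+|x|)^{-n-1}$, and Schur's test applies.
\end{proof}

\begin{proposition}[Tomas--Stein on sheets]\label{ts}
If $X$ is a union of $M\ge1$ sheets, then
\[
 \lambda_1(X)\lesssim M^{2/(m+2)+\eps}.
\]
\end{proposition}

\begin{proof}
We may take the sheets to be disjoint. The matrix entries with $|x-x'|\le1$ contribute $O(1)$ to the norm. For the others we use the Whitney decomposition. Call two cubes adjacent if their closures meet. Each pair with $|x-x'|>1$ lies in exactly one product $Q\times Q'$ of nonadjacent dyadic cubes, of a common side $d\ge1$, whose parents are adjacent. On this product $d\le|x-x'|\le4d$. Each $Q$ is paired with boundedly many $Q'$, so the part of the matrix at scale $d$ has norm
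\[
 \lesssim\sup_{Q,Q'}\|\one_{X\cap Q}T_1T_1^*\one_{X\cap Q'}\|.
\]
We bound this in two ways. Parseval's identity on each of the $d$ lattice hyperplanes $t=\text{const}$ meeting $Q$ gives $\|\one_QT_1\|^2\le d$, and likewise for $Q'$. So the supremum is at most $d$. On the other hand, the sheets split the operator into $M\times M$ blocks, each covered by Proposition~\ref{dispersion}. So the supremum is $O(Md^{-m/2+\eps})$.

Use the first bound for $d\le d_0=M^{2/(m+2)}$ and the second for $d>d_0$. Summing over dyadic $d$ gives
\[
 \lambda_1(X)\lesssim d_0+Md_0^{-m/2+\eps}\lesssim d_0^{1+\eps}\le M^{2/(m+2)+\eps}.\qedhere
\]
\end{proof}

The next lemma is the reason that no epsilon removal is needed.

\begin{lemma}\label{localization}
If $D\ge(\#X)^4$, then $\lambda_i(X)\lesssim1+\max_Q\lambda_i(X\cap Q)$, where $Q$ runs over the grid of side $D$.
\end{lemma}

\begin{proof}
Single points are sheets. Proposition~\ref{dispersion}, with $i$ as the distinguished index, therefore gives $|G_i(x)|\lesssim|x|^{-1/4}$ for $x\in\Z^n\setminus\{0\}$. Color the grid with $2^n$ colors so that distinct cubes of the same color are at least $D$ apart. By subadditivity we may assume that $X$ meets only one color. The entries outside the diagonal blocks $(X\cap Q)\times(X\cap Q)$ are then $O(D^{-1/4})$. By Schur's test they contribute $O(D^{-1/4}\#X)=O(1)$.
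\end{proof}

\section{Counting on a tree of cubes}

The Loomis--Whitney inequality forces every finite set to contain a large sheet or a large spacelike subset.

\begin{lemma}\label{count}
Let $J\ge0$ be an integer. Every finite $X\subset\Z^n$ has subsets $Y_1,\ldots,Y_k$ with
\begin{equation}\label{counteq}
 (\#X)^{k-1}\le K^{\eps J}\prod_{i=1}^k\#Y_i
\end{equation}
such that, for each cube $Q$ in the grid of side $K^J$, the set $Y_1\cap Q$ is a sheet and $Y_i\cap Q$ is $i$-spacelike for $2\le i\le k$.
\end{lemma}

\begin{proof}
By pigeonholing, there is $X_0\subset X$ with $\#X_0\ge(L+1)^{-nJ}\#X$ on which each integer $\lfloor x_l/K^j\rfloor$, for $1\le l\le n$ and $0\le j<J$, is constant modulo $L+1$. For $x,x'\in X_0$ and $j<J$, it follows that
\begin{equation}\label{gap}
 \lfloor x_l/K^j\rfloor\ne\lfloor x'_l/K^j\rfloor
 \quad\Longrightarrow\quad|x_l-x_l'|>LK^j.
\end{equation}
For a cube $Q$, let $\alpha_1(Q)$ be the largest size of a sheet in $X_0\cap Q$. For $2\le i\le k$, let $\alpha_i(Q)$ be the largest size of an $i$-spacelike subset of $X_0\cap Q$. With $s=1/(k-1)$, we claim that
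\begin{equation}\label{tree}
 \#(X_0\cap Q)\le\prod_{i=1}^k\alpha_i(Q)^s
\end{equation}
for every $Q$ in the grid of side $K^j$, $0\le j\le J$.

For $j=0$ the cube contains at most one point of $X_0$, and the claim is clear. Assume it for some $j<J$, and let $Q$ have side $K^{j+1}$. Index its children of side $K^j$ as $Q_{a,b}$. Here $a\in\{0,\ldots,K-1\}^{m+1}$ gives the position in $w$, and $b=(b_2,\ldots,b_k)$ gives the position in $y=(x_2,\ldots,x_k)$.

Fix $a$, and choose a sheet in each $X_0\cap Q_{a,b}$. Points from different children satisfy $|w-w'|<K^j$ and, by \eqref{gap}, $|y-y'|>LK^j$. The union is therefore a sheet, and
\begin{equation}\label{gluesheet}
 \sum_b\alpha_1(Q_{a,b})\le\alpha_1(Q)\qquad\text{for every }a.
\end{equation}
Next fix $i\ge2$. Choose one child from each row parallel to the $i$th axis, and an $i$-spacelike subset of $X_0$ in each chosen child. Points from different chosen children satisfy $|x_i-x_i'|<K^{j+1}$ and $|\hat x_i-\hat x_i'|>K^j$. The union is therefore $i$-spacelike, and
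\begin{equation}\label{gluespace}
 \sum_a\beta_i(a)\le\alpha_i(Q),\qquad\text{where}\quad
 \beta_i(a)=\sum_{(b_l)_{l\ne i}}\max_{b_i}\alpha_i(Q_{a,b}).
\end{equation}

For fixed $a$, apply External input~\ref{lw} on the slice $\{(0,b)\}\subset\Z^k$. We take $g_1(b)=\alpha_1(Q_{a,b})$, and for $i\ge2$ we take $g_i=\max_{b_i}\alpha_i(Q_{a,b})$, extended by zero off the slice. The induction hypothesis and \eqref{gluesheet} give
\[
 \#(X_0\cap Q)\le\sum_a\sum_b\prod_{i=1}^k\alpha_i(Q_{a,b})^s
 \le\alpha_1(Q)^s\sum_a\prod_{i=2}^k\beta_i(a)^s.
\]
H\"older's inequality with $k-1$ factors and \eqref{gluespace} now prove \eqref{tree}.

Finally, let $Y_i$ be the union, over the cubes of side $K^J$, of sets attaining $\alpha_i(Q)$. Sum \eqref{tree} over these cubes, bound $\alpha_1(Q)$ by $\#Y_1$, and apply H\"older's inequality to the other factors. This gives $\#X_0\le\prod_i(\#Y_i)^s$. Since $(L+1)^{nk}\le K^\eps$, we obtain \eqref{counteq}.
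\end{proof}

\section{Level sets}

\begin{proposition}\label{level}
Let $\|f_i\|_2\le1$ and $H_i>0$. Suppose that $X\subset\Z^n$ has $N\ge1$ points, and that $|T_if_i|\ge H_i$ on $X$ for every $i$. Then
\begin{equation}\label{leveleq}
 (H_1\cdots H_k)^{(n+k)/k}\lesssim N^{-(n+k-2)/2+2n\eps}.
\end{equation}
\end{proposition}

\begin{proof}
By symmetry we may assume that $H_1=\max_iH_i$. Let $J$ be the least nonnegative integer with $K^J\ge N^4$, so that $K^{\eps J}\lesssim N^{4\eps}$.

Apply Lemma~\ref{count} to any subset of $X$ with at least $N/2$ points. For $i\ge2$, Lemmas~\ref{spacelikelemma} and~\ref{localization} give $H_i^2\,\#Y_i\le\lambda_i(Y_i)\lesssim1$. Hence
\[
 \#Y_1\gtrsim N^{k-1-4\eps}(H_2\cdots H_k)^2.
\]
Starting from $X$, remove such a set $Y_1$ and repeat until fewer than $N/2$ points remain. The removed sets are nonempty and disjoint, so their number $M$ satisfies
\begin{equation}\label{number}
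 M\le N,\qquad M\lesssim N^{2-k+4\eps}(H_2\cdots H_k)^{-2}.
\end{equation}
Their union $Z$ has at least $N/2$ points, and it meets each cube of the grid of side $K^J$ in a union of $M$ sheets. By Lemma~\ref{localization} and Proposition~\ref{ts},
\[
 NH_1^2\lesssim\lambda_1(Z)\lesssim N^\eps M^{2/(m+2)}.
\]
Raise this to the power $(m+2)/2$ and insert \eqref{number}. Since $m+2k=n+k$ and $4+(m+2)/2\le2n$, the result is
\[
 H_1^m(H_1\cdots H_k)^2\lesssim N^{-(n+k-2)/2+2n\eps}.
\]
Now use $H_1\ge(H_1\cdots H_k)^{1/k}$.
\end{proof}

\begin{proof}[Proof of the global estimate]
The case $p=\infty$ is Cauchy--Schwarz. Fix $\pc<p<\infty$, and choose $0<\eps<1/4$ so small that
\[
 0<p_1:=\frac{2(n+k)}{k(n+k-2-4n\eps)}<p.
\]
Fix a tuple $(\zeta_1,\ldots,\zeta_k)$ and carry out the construction of Section~\ref{normalform}. Let $\|f_i\|_2\le1$, so that $|T_if_i|\le1$. For dyadic $H_1,\ldots,H_k\le1$, Proposition~\ref{level} shows that $O((H_1\cdots H_k)^{-p_1})$ lattice points satisfy $H_i\le|T_if_i|<2H_i$ for all $i$. Therefore
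\[
 \sum_{x\in\Z^n}\prod_{i=1}^k|T_if_i(x)|^p
 \lesssim\sum_{H_1,\ldots,H_k}(H_1\cdots H_k)^{p-p_1}\lesssim1.
\]
Translating $x$ by $v$ multiplies $f_i$ by the unimodular function $e(v\cdot\Sigma_i)$. The same bound thus holds on $v+\Z^n$, and integration over $v\in[0,1)^n$ gives it on $\R^n$.

By \eqref{change}, every tuple has a product neighborhood such that \eqref{global} holds for inputs supported there. Finitely many of these neighborhoods cover $S_1\times\cdots\times S_k$. By the Lebesgue number lemma, we can partition each $S_i$ into finitely many measurable pieces so that every product of pieces lies in one of them. Expanding $\prod_iE_if_i$ and using the quasi-triangle inequality in $L^p$ proves \eqref{global}.
\end{proof}

\begin{proof}[Deduction of the local estimate]
Given $\eps>0$, choose $p>\pc$ with $n(1/\pc-1/p)\le\eps$. H\"older's inequality on $B_R$ and \eqref{global} give \eqref{local}.
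\end{proof}

\section{The range of exponents}

The standard Knapp example shows that $\pc$ cannot be lowered. In the coordinates of Section~\ref{normalform}, taken at interior points of the patches, let $f_i$ be the normalized indicator function of $\{|\eta|\le R^{-1},\ |\omega|\le R^{-1/2}\}$. For large $R$ and a small fixed $c>0$, we have $|T_if_i|^2\gtrsim R^{-(n+k-2)/2}$ on the box
\[
 |t|,|y|\le cR,\qquad|z|\le cR^{1/2}.
\]
Its volume is comparable to $R^{(n+k)/2}$, so \eqref{global} forces $p\ge\pc$. The lattice points of this box lie on $M\asymp R^{(m+2)/2}$ flat sheets and carry energy at least a constant times $R\asymp M^{2/(m+2)}$. Thus the exponent in Proposition~\ref{ts} is also optimal, apart from $\eps$.

Lemmas~\ref{fft} and~\ref{count} both lose a small power, and we make no claim about the global estimate at $p=\pc$.

\section{Acknowledgements}

This article was written by an AI system. The acknowledgements of \cite{Temur} mention a manuscript that claims the estimate for all $k$, and report counterexamples to the abstract theorem on which it rests. We have not seen that manuscript and do not use it.

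\end{document}
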